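\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Pleijel's constant is exponentially sharp for the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Pleijel's theorem, a $k$-th Dirichlet eigenfunction of a bounded open set in $\R^d$ has at most $(\gamma(d)+o(1))k$ nodal domains, where $\gamma(d)^{1/d}\to 2/e$. Products of sines in a box only reach the smaller rate $\sqrt{2/(\pi e)}$. We show that $2/e$ is the rate of the optimal constant for Euclidean domains. In large dimension, every eigenvalue $\lambda_k$ of the cube above an explicit threshold has an eigenfunction with $(2/e)^{d+o(d)}k$ nodal domains. In particular, the higher-dimensional analogue of Polterovich's conjecture fails by an exponential factor.
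\end{abstract}\medskip

\noindent Keywords: Dirichlet Laplacian, Nodal domains, Pleijel constant, Faber--Krahn inequality, High dimension.

\section{Introduction and main result}\label{S-intro}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded open set, and let $\lambda_1\le\lambda_2\le\cdots$ be its Dirichlet eigenvalues, repeated according to multiplicity. The \emph{nodal domains} of a real eigenfunction $u$ are the components of $\{u\ne0\}$, and $\mu(u)$ stands for their number. We write $M(\lambda_k)$ for the maximum of $\mu(u)$ over the eigenspace of $\lambda_k$, and set
$$
\Pl(\Omega)=\limsup_{k\to\infty}\frac{M(\lambda_k)}{k}\,,\qquad \Pl(d)=\sup_{\Omega\subset\R^d}\Pl(\Omega)\,.
$$
Let $\omega_d$ be the volume of the unit ball, and $j_{\nu,l}$ the $l$-th positive zero of the Bessel function $J_\nu$. Then $\kappa_d=(2\pi)^{-d}\omega_d$ is the constant in Weyl's law, and $v_d=\omega_d\,(j_{d/2-1,1})^d$ is the volume of the ball whose first eigenvalue is $1$.

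Courant's theorem gives $M(\lambda_k)\le k$. The following improvement is due to Pleijel \cite{Pl} in the plane, and to B\'erard and Meyer \cite{BeMe} in general.

\begin{theorem}\label{T-pl}
For every $d\ge2$, one has $\Pl(d)\le\gamma(d):=(\kappa_dv_d)^{-1}<1$.
\end{theorem}

This leaves the problem of finding the optimal constant $\Pl(d)$. Bourgain \cite{Bo} and Steinerberger \cite{St} showed that $\gamma(2)$ can be lowered slightly, and Donnelly \cite{Do} treated higher dimensions. In the other direction, the best Euclidean examples we know of are the products of sines in a box. They give
\begin{equation}\label{E-box}
\Pl(d)\ge\rho(d):=\frac{2^d}{\omega_d\,d^{d/2}}\,,
\end{equation}
see \cite{BGS} for $d=2$ and Bobkov \cite{Bob} for all $d$. Polterovich \cite{Pol} conjectured that $\rho(2)=2/\pi$ is optimal in the plane, see also \cite{HHO}. The analogous statement in dimension $d$ would be $\Pl(d)=\rho(d)$.

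The two bounds are exponentially far apart (see \cite{HPS} for a study of $\gamma(d)$):
$$
\rho(d)^{1/d}\to\sqrt{\frac{2}{\pi e}}\approx0.484\,,\qquad \gamma(d)^{1/d}\to\frac2e\approx0.736\,.
$$
Equality in Pleijel's argument would require filling space with equal balls, and packings of equal balls have exponentially small density. One could therefore expect the upper bound to be off by an exponential factor. We prove that it is not.

\begin{theorem}\label{T-main}
There are absolute constants $C$ and $d_0$ with the following property. If $d\ge d_0$, then every Dirichlet eigenvalue $\lambda_k\ge e^{\sqrt d}$ of the cube $\cC_d=(0,\pi)^d$ satisfies
$$
\exp\big(-C\,d^{38/39}\big)\,\gamma(d)\ \le\ \frac{M(\lambda_k)}{k}\ \le\ 2\,\gamma(d)\,.
$$
\end{theorem}

Together with Theorem~\ref{T-pl}, this determines the exponential order of the optimal constant.

\begin{corollary}\label{C-main}
One has
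$$
\lim_{d\to\infty}\Pl(d)^{1/d}=\lim_{d\to\infty}\Pl(\cC_d)^{1/d}=\frac2e\,.
$$
In particular, $\Pl(\cC_d)\ge(3/2)^d\rho(d)$ for all large $d$.
\end{corollary}

\noindent\textbf{Remarks}. (i) The domain is fixed and the metric is flat. The only freedom we use is the multiplicity of the eigenvalues. (ii) The exponent $38/39$ has not been optimized, and $d_0$ is very large. We obtain nothing new in small dimensions, and we do not determine the subexponential factor in $\Pl(d)$.\medskip

For the upper bound we follow the paper of B\'erard and Helffer \cite{BH}, continued in \cite{vdBG}. They make Pleijel's argument effective by comparing the Faber--Krahn volume with an explicit lower bound on the counting function, and they deduce bounds on Courant-sharp eigenvalues. Their comparison gives the upper bound in Theorem~\ref{T-main} at once. The Faber--Krahn volume and an eigenvalue count also appear in our proof of the lower bound.

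Several other ingredients have antecedents. Nazarov and Sodin \cite{NS} create nodal domains from a zonal function which dominates a random remainder. Eigenfunctions of tori with a prescribed local shape are constructed in \cite{EPT}. Neither construction aims at a density of nodal domains comparable with \eqref{E-box}. That tiles in high dimension can behave much like balls is the theme of \cite{KORW}. Finally, a random construction in blocks of moderate dimension, followed by a product, is a familiar scheme in coding theory.\medskip

\noindent\textbf{Organization of the paper.}\\
Section~\ref{S-pl} proves the upper bound and describes how the argument will be reversed. Section~\ref{S-block} contains the construction in one block of variables. In Section~\ref{S-eig} we assemble the blocks into eigenfunctions and finish the proof. Section~\ref{S-ex} discusses other domains.

\section{Pleijel's argument and its reversal}\label{S-pl}

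We first record the size of the constants. By Stirling's formula and the estimate $j_{\nu,1}=\nu+O(\nu^{1/3})$, see \cite[9.5.14]{AS},
\begin{equation}\label{E-size}
v_d=\Big(\frac{\pi e d}{2}\Big)^{d/2}e^{O(d^{1/3})}\,,\qquad \gamma(d)=\Big(\frac2e\Big)^{d}e^{O(d^{1/3})}\,.
\end{equation}

Let $\lambda=\lambda_k$ be an eigenvalue of $\cC_d$. By the Faber--Krahn inequality, each nodal domain has volume at least $v_d\lambda^{-d/2}$, so that
\begin{equation}\label{E-fk}
M(\lambda)\le\pi^d\lambda^{d/2}/v_d\,.
\end{equation}
The eigenvalues are the numbers $|\zeta|^2$, where $\zeta$ has positive integer coordinates. Attaching to each $\zeta$ the cube $\zeta-[0,1]^d$, and comparing with the balls of radii $\sqrt\lambda-\sqrt d$ and $\sqrt\lambda$, we get
\begin{equation}\label{E-count}
\big(1-d^{3/2}\lambda^{-1/2}\big)\,\kappa_d\pi^d\lambda^{d/2}\le k\le\kappa_d\pi^d\lambda^{d/2}\,.
\end{equation}
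Hence $M(\lambda_k)\le2\gamma(d)k$ as soon as $\lambda_k\ge4d^3$. This is the upper bound in Theorem~\ref{T-main}. By \eqref{E-count}, the lower bound follows if we prove that
\begin{equation}\label{E-goal}
M(\lambda)\ge\exp\big(-Cd^{38/39}\big)\,\pi^d\lambda^{d/2}/v_d\qquad\text{for every integer }\lambda\ge e^{\sqrt d}\,.
\end{equation}

Here is the idea behind \eqref{E-goal}. On a large torus of dimension $m$, the normalized kernel of a thin spectral window resembles the ground state of a ball of volume $v_m$. Near the boundary of that ball it has size $\gamma(m)^{1/2}$, up to powers of $m$. We add random translates of this kernel, with density $\theta/v_m$. A lower bound on the number of eigenvalues in the window shows that the interference has size $(\theta\gamma(m))^{1/2}$, again up to powers of $m$. So $\theta$ only needs to be polynomially small.

At this density each ball meets exponentially many others, although the overlaps carry little of its mass. To separate the balls we need walls, and walls require higher frequencies. We pay for these frequencies only once, by taking $n$ blocks of $m$ variables and a sum of products in which a single factor carries the walls. Four more variables then give an exact eigenfunction.\medskip

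\noindent\textbf{Conventions}. From now on, $m$ is a sufficiently large integer, $n$ is an integer with $m^{25}/2\le n\le2m^{25}$, and
$$
\delta=m^{-3},\qquad s=m^{-8},\qquad \eta=m^{-30},\qquad \theta=m^{-170},\qquad q=2^{10m}.
$$
The positive constants $c$, $C$, and those implied by $O(\cdot)$, are absolute and may change from line to line. A \emph{sine polynomial with denominator $q$} is a real trigonometric polynomial which is odd in each variable, and whose frequencies have coordinates in $q^{-1}\Z$. The sum of the moduli of its Fourier coefficients is denoted by $\|\cdot\|_*$.

\section{A lower bound on the counting function and the packing of ground states}\label{S-block}

In this section we work in $\R^m$, and we write $A=\Delta+1$ and $\gamma=\gamma(m)$. The function $F$ below is the superposition of ground states, and $f$ carries the walls.

\begin{proposition}\label{P-block}
There are sine polynomials $F,f$ on $\R^m$, with denominator $q$, such that $\|F\|_*,\|f\|_*\le e^{Cm^2}$, the frequencies of $F$ satisfy $\big||\zeta|^2-1\big|\le2\eta$, those of $f$ satisfy $|\zeta|\le m^6$, and the following holds.

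There are at least $\theta(\pi q)^m/(2v_m)$ disjoint open sets $U$ with $\overline U\subset(0,\pi q)^m$. Each comes with a point $x_U\in U$ and a continuous function $w$ on $\overline U$. After multiplying both $F$ and $f$ by a sign depending on $U$, we have on $\overline U$, for all $l\ge0$,
\begin{gather}
F,\,w\ge e^{-m},\qquad |A^lF|\le(4\eta)^lF,\qquad |A^lf|\le C\,l!\,m^{10l}\,w\,,\label{P1}\\
(A+\delta)f\ge\tfrac13\delta\,w\,,\qquad f\le3F-\tfrac12w\,,\label{P2}
\end{gather}
and moreover
\begin{equation}\label{P3}
w\ge12nF\ \text{ on }\partial U\,,\qquad f(x_U)\ge w(x_U)\,.
\end{equation}
\end{proposition}

\subsection{The ground state of the ball}

Put $\nu=m/2-1$ and $j=j_{\nu,1}\sim m/2$. Let $\varphi(x)$ be the mean of $e^{ix\cdot\omega}$ over the unit sphere. Then $A\varphi=0$ and $|\varphi|\le\varphi(0)=1$. By \cite[9.5.10]{AS},
$$
\varphi(x)=\Gamma(\tfrac m2)\Big(\frac2{|x|}\Big)^{\nu}J_\nu(|x|)=\Big(1-\frac{|x|^2}{j^2}\Big)P(|x|)\,,\qquad P(r)=\prod_{l\ge2}\Big(1-\frac{r^2}{j_{\nu,l}^2}\Big).
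$$
We have $\sum_lj_{\nu,l}^{-2}=1/(2m)$, and $j_{\nu,2}\ge j+\pi$ by Sturm comparison. Therefore $P$ is positive and decreasing on $[0,j+1]$, and $|P'/P|\le Cm$ there. Since $\gamma=2^{m-2}m^2\,\Gamma(\frac m2)^2j^{-m}$, and $|J_\nu'(j)|\ge cm^{-2/3}$ by \cite[9.5.18]{AS}, differentiation at $|x|=j$ gives
\begin{equation}\label{E-P}
P(j)^2=\frac{j^4}{4m^2}\,J_\nu'(j)^2\,\gamma\ \ge\ \gamma\ \ge\ e^{-m}\,.
\end{equation}

Let $\varphi_t(x)=\varphi(\sqrt{1+t}\,x)$, so that $A\varphi_t=-t\varphi_t$. For $|t|\le\delta$ and $|x|\le j+\frac12$, the bound on $P'/P$ yields
\begin{equation}\label{E-phit}
\varphi_t(x)=\Big(1-(1+t)\frac{|x|^2}{j^2}\Big)P(|x|)\,\big(1+O(1/m)\big)\,.
\end{equation}
Set
$$
\psi=\varphi_{-\delta}\,,\qquad B=B(0,j)\,,\qquad B'=B\big(0,j/\sqrt{1-\delta}\big)\subset B(0,j+\tfrac12)\,.
$$
Thus $|B|=v_m$, and $\psi$ is the Dirichlet ground state of $B'$. If $x\in\overline B$ and $|z|\le\delta$, then $x+z\in B'$, and \eqref{E-phit} gives
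\begin{gather}
\psi(x)\ge\tfrac12\delta P(|x|)\ge e^{-m},\qquad \varphi_\delta(x)=2\varphi(x)-\psi(x)+O(\psi(x)/m)\,,\label{E-psi1}\\
\psi(x+z)=\big(1+O(1/m)\big)\psi(x)\,,\qquad |\varphi_\delta(x+z)|\le2\psi(x)\,.\label{E-psi2}
\end{gather}
Also $0\le\varphi\le\psi$ on $\overline B$, because $\varphi$ is radially decreasing there.

\subsection{Random centres}

Let $\T=(\R/2\pi q\Z)^m$. Round each point $\xi$ of the shell $\mathcal S=\{1-\eta\le|\xi|^2\le1\}$ to the nearest point of $q^{-1}\Z^m$. Let $c_\zeta$ be the proportion of $\mathcal S$ which is rounded to $\zeta$. These numbers sum to $1$, are invariant under sign changes of the coordinates, and vanish unless $\big||\zeta|^2-1\big|\le2\eta$. Since $|\mathcal S|\ge\eta\,\omega_m$,
\begin{equation}\label{E-weyl}
\sum_\zeta c_\zeta^2\le\max_\zeta c_\zeta\le\frac1{\eta\,\kappa_m|\T|}\,.
\end{equation}
This is the form in which we use the counting function. It expresses that $\T$ has at least $\eta\kappa_m|\T|$ eigenvalues in $[1-2\eta,1+2\eta]$.

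Define $\mathcal K(x)=\sum_\zeta c_\zeta e^{i\zeta\cdot x}$. Rounding moves $\xi$ by at most $\sqrt m/q$. Along the way, for $|x|\le j$, the $\xi$-gradient of $(1-|\xi|^2)^le^{i\xi\cdot x}$ is at most $(2\eta)^l(2l/\eta+m)$. Hence, for $x\in\overline B$ and $l\ge0$,
\begin{equation}\label{E-round}
\Big|A^l\mathcal K(x)-\frac1{|\mathcal S|}\int_{\mathcal S}(1-|\xi|^2)^l\,\varphi(|\xi|x)\,d\xi\Big|\le(4\eta)^l\,2^{-9m}\,.
\end{equation}

Let $S=\lceil\theta(\pi q)^m/v_m\rceil$, so that $2^mS\le2\theta|\T|/v_m$. Choose $a_1,\dots,a_S$ independently and uniformly in $\T$. The group $\{\pm1\}^m$ acts by sign changes, and we put $\sgn\epsilon=\epsilon_1\cdots\epsilon_m$. The $2^mS$ points $\epsilon a_i$, almost surely distinct, are called \emph{centres}. Define
$$
F(x)=\sum_{i=1}^S\sum_\epsilon(\sgn\epsilon)\,\mathcal K(x-\epsilon a_i)\,,\qquad R_i(x)=F(a_i+x)-\mathcal K(x)\,.
$$
Then $F$ is a sine polynomial with the required frequencies, and $\|F\|_*\le2^mS\le e^{Cm^2}$.

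\begin{lemma}\label{L-var}
For all $x\in\R^m$, all $l\ge0$ and all multi-indices $\alpha$,
$$
\big(\E\,|\partial^\alpha A^lR_i(x)|^2\big)^{1/2}\le2^{|\alpha|}(2\eta)^l\cdot2m^{-70}\sqrt\gamma\,.
$$
\end{lemma}

\noindent\textbf{Proof}. The argument only uses the moduli of the Fourier coefficients, and $\partial^\alpha A^l$ multiplies these by at most $2^{|\alpha|}(2\eta)^l$. We may therefore take $\alpha=0$ and $l=0$.

An index $i'\ne i$ contributes
$$
\sum_\zeta c_\zeta\,e^{-i\zeta\cdot a_{i'}}\sum_\epsilon(\sgn\epsilon)\,e^{i\epsilon\zeta\cdot(a_i+x)}\,.
$$
The inner sum vanishes if a coordinate of $\zeta$ is zero. The remaining terms are distinct characters of $(a_i,a_{i'})$, with mean zero in $a_{i'}$. So the contributions of different $i'$ are orthogonal. By \eqref{E-weyl}, the second moment of their sum is at most
\begin{equation}\label{E-key}
2^mS\sum_\zeta c_\zeta^2\ \le\ \frac{2\theta}{\eta}\,\frac1{\kappa_mv_m}\ =\ 2m^{-140}\gamma\,.
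\end{equation}

There remain the terms $\mathcal K(x+a_i-\epsilon a_i)$ with $\epsilon$ not the identity. Suppose for instance that $\epsilon_1=-1$. For each $t$, the sum of the $c_\zeta$ with $\zeta_1=t$ is at most $\omega_{m-1}/(q\eta\omega_m)\le m/(q\eta)$. By Parseval's identity in the first coordinate of $a_i$, the term has second moment at most $m/(q\eta)$. These terms thus contribute at most $2^m(m/q\eta)^{1/2}\le2^{-3m}$ to the $L^2$ norm, which is negligible by \eqref{E-P}.\hfill$\square$\medskip

Introduce the majorant
$$
R_i^*(x)=\sum_{l,\alpha}(4\eta)^{-l}\,\frac{\delta^{|\alpha|}}{\alpha!}\,|\partial^\alpha A^lR_i(x)|\,.
$$
By the lemma, $\E R_i^*(x)\le4e^{2\delta m}m^{-70}\sqrt\gamma$. By Taylor's formula,
\begin{equation}\label{E-major}
|A^lR_i(x')|\le(4\eta)^lR_i^*(x)\qquad\text{whenever }|x-x'|\le\delta\,.
\end{equation}
Let $Z_i$ be the set of $x\in B'$ such that either $R_i^*(x)>m^{-30}\sqrt\gamma$, or $a_i+x$ is within distance $j+1$ of a centre other than $a_i$.

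For fixed $x$, the first event has probability $O(m^{-40})$. The second has probability at most
$$
2^mS\,(1+1/j)^m\,v_m/|\T|+2^mm/q=O(\theta)\,,
$$
where the last term accounts for the reflections of $a_i$. Therefore
\begin{equation}\label{E-bad}
\mathbb P(x\in Z_i)\le m^{-39}\qquad\text{for every }x\in B'.
\end{equation}

\subsection{Walls around the exceptional sets}

Let $p_t(x)=(4\pi t)^{-m/2}e^{-|x|^2/4t}$. Let $H_t$ be the semigroup generated by $A+2\delta$ in $B'$, with the Dirichlet condition. It preserves positivity, and $H_t\psi=e^{3\delta t}\psi$. Put
$$
\sigma_i=m^{34}\,\psi\,\mathbf 1_{Z_i}\,,\qquad g_i=\int_0^{1/\delta}H_t\sigma_i\,dt\,,\qquad \beta_i=\frac{\int_{B'}\sigma_i\psi}{\int_{B'}\psi^2}\,,
$$
and extend $g_i$ by zero outside $B'$. Then $0\le g_i\le e^3m^{37}$.

By \eqref{E-bad}, we have $\E g_i\le e^3m^{-2}$ everywhere, and $\E\beta_i\le m^{-5}$. Call the index $i$ \emph{good} if
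\begin{equation}\label{E-good}
(p_s*g_i)(0)\le m^{-1}\qquad\text{and}\qquad\beta_i\le m^{-4}\,.
\end{equation}
Each index is good with probability $1-O(1/m)$. \emph{We now fix distinct centres for which at least $S/2$ indices are good.}

\begin{lemma}\label{L-wall}
Let $i$ be good, and let $x\in\overline B$. Then
\begin{equation}\label{E-super}
(A+2\delta)(p_s*g_i)(x)\le Cm^{-4}\psi(x)\,.
\end{equation}
If moreover $B(x,\delta)\subset Z_i$, then $(p_s*g_i)(x)\ge\frac18m^{26}\psi(x)$.
\end{lemma}

\noindent\textbf{Proof}. The first two Dirichlet eigenvalues of $B'$ differ by at least $c/m$. For radial modes this follows from $j_{\nu,2}\ge j+\pi$. For the other modes it follows from the centrifugal term, which is at least $(m-1)/|x|^2$.

We have $\|H_1\|_{L^2\to L^\infty}\le C$, by comparison with the free heat kernel, and $\|\sigma_i\|_2\le e^{Cm\ln m}$. Since $1/\delta=m^3$, splitting off the component of $\sigma_i$ along $\psi$ gives
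\begin{equation}\label{E-g}
(A+2\delta)g_i=H_{1/\delta}\sigma_i-\sigma_i\le e^3\beta_i\psi+e^{-cm^2}\qquad\text{in }B'.
\end{equation}

Let $0\le\chi\le1$ be a smooth radial cutoff supported in $B(0,\delta)$, equal to $1$ on $B(0,\delta/2)$, with $|\nabla\chi|+|\Delta\chi|\le Cm/\delta^2$. Testing \eqref{E-g} against $(\chi p_s)(x-\cdot)$, and using \eqref{E-psi1} and \eqref{E-psi2}, bounds the contribution of $\chi p_s$ to \eqref{E-super} by $Cm^{-4}\psi(x)$. Since $\delta^2/s=m^2$, we also have $\|(A+2\delta)((1-\chi)p_s)\|_1\le e^{-cm^2}$. This proves \eqref{E-super}.

Assume now that $B(x,\delta)\subset Z_i$. By Doob's inequality, the Brownian motion generated by $\Delta$ travels a distance $\delta/2$ before time $s$ with probability at most $8ms/\delta^2=8/m$. With \eqref{E-psi2}, it follows that $H_t\sigma_i\ge\frac14m^{34}\psi(x)$ on $B(x,\delta/2)$ for $t\le s$. So $g_i\ge\frac14m^{26}\psi(x)$ on this ball, which carries more than half of the mass of $p_s(x-\cdot)$.\hfill$\square$

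\subsection{Proof of Proposition~\ref{P-block}}

Let $D_i$ be the set of $x\in B'$ such that $a_i+x$ lies in no ball $a+B'$ with $a$ a centre other than $a_i$. The sets $\epsilon(a_i+D_i)$ are pairwise disjoint in $\T$. For good $i$, put
$$
w=\psi+p_s*g_i\,,
$$
and let $U_i$ be the component of $\{x\in B: w(x)<20n\varphi(x)\}$ which contains $0$. It exists by \eqref{E-good}. We have $\overline{U_i}\subset B$, and $w=20n\varphi$ on $\partial U_i$.\medskip

\noindent\emph{The estimates for $F$.} Let $x\in\overline{U_i}$. Then $(p_s*g_i)(x)\le40m^{25}\psi(x)$. By Lemma~\ref{L-wall}, the ball $B(x,\delta)$ contains a point outside $Z_i$. Using \eqref{E-major}, we deduce
\begin{equation}\label{E-clean}
B(x,\delta)\subset D_i\,,\qquad|A^lR_i(x)|\le(4\eta)^l\,m^{-30}\sqrt\gamma\,.
\end{equation}
Next, $\varphi(x)\ge\psi(x)/(20n)$. By \eqref{E-P} and \eqref{E-psi1}, this implies
$$
1-|x|^2/j^2\ge cm^{-28},\qquad\varphi(x)\ge cm^{-28}\sqrt\gamma\,.
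$$
The first inequality and \eqref{E-phit} show that $\varphi(|\xi|x)=(1+O(1/m))\varphi(x)$ for $\xi\in\mathcal S$. Combining this with \eqref{E-round} and \eqref{E-clean}, we obtain
\begin{equation}\label{E-F}
F(a_i+x)=\big(1+O(1/m)\big)\varphi(x)\ge e^{-m},\qquad|A^lF(a_i+x)|\le(4\eta)^lF(a_i+x)\,.
\end{equation}
This proves the assertions on $F$ in \eqref{P1} and \eqref{P3}. The bound $w\ge e^{-m}$ follows from \eqref{E-psi1}.\medskip

\noindent\emph{The definition of $f$.} Let $h_i=\varphi_\delta+\frac14\psi-g_i$ on $\R^m$. Define $h$ on $\T$ by
$$
h\big(\epsilon(a_i+x)\big)=(\sgn\epsilon)\,h_i(x)\qquad(x\in D_i)\,,
$$
and $h=0$ elsewhere. It is odd in each variable, and $|h|\le Cm^{37}$. Let $f$ be the part of the Fourier series of $p_s*h$ with frequencies $|\zeta|\le m^6$. Then $\|f\|_*\le Cm^{37}(3qm^6)^m\le e^{Cm^2}$. Using $t^l\le l!\,e^t$ with $t=s|\zeta|^2/2$, we bound the discarded part:
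\begin{equation}\label{E-trunc}
|A^l(f-p_s*h)|\le Cm^{37}\,l!\,(2/s)^l\,e^{-m^4/4}\sum_{\zeta}e^{-s|\zeta|^2/4}\le l!\,m^{10l}e^{-m^2}.
\end{equation}

\noindent\emph{The estimates for $f$.} For complex $t$ with $|t-s|\le s/m^2=m^{-10}$, the formula for $p_t$ gives
$$
|p_t|\le Cp_s\ \text{ on }B(0,\delta)\,,\qquad\int_{|z|\ge\delta}|p_t(z)|\,dz\le C2^me^{-m^2/16}\,.
$$
Apply Cauchy's inequalities to $t\mapsto e^t(p_t*v)(x)$, where $v$ is any bounded function. The result is
\begin{equation}\label{E-cauchy}
|A^l(p_s*v)(x)|\le C\,l!\,m^{10l}\Big(\int_{|z|<\delta}p_s(z)\,|v(x-z)|\,dz+e^{-cm^2}\|v\|_\infty\Big).
\end{equation}

Let $x\in\overline{U_i}$. By \eqref{E-clean}, the function $v=h(a_i+\cdot)$ equals $h_i$ on $B(x,\delta)$. There, $|h_i|\le C\psi(x)+g_i$ by \eqref{E-psi2}. So \eqref{E-trunc} and \eqref{E-cauchy} give the last inequality in \eqref{P1}.

Applying \eqref{E-cauchy} to $v-h_i$, we also find that
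$$
A^lf(a_i+x)=A^l(p_s*h_i)(x)+O(e^{-cm^2})\qquad(l=0,1)\,.
$$
Recall that $p_s*\varphi_t=e^{-s(1+t)}\varphi_t$. By \eqref{E-psi1}, with the right-hand side evaluated at $x$,
$$
f(a_i+x)=2\varphi-\tfrac34\psi-p_s*g_i+O(\psi/m)\,.
$$
This is at most $2\varphi-\frac12w$, which with \eqref{E-F} proves the second inequality in \eqref{P2}. At $x=0$ it equals $\frac54+O(1/m)$, whereas $w(0)\le1+1/m$. This proves the second inequality in \eqref{P3}.

Finally, $(A+\delta)\varphi_\delta=0$ and $(A+\delta)\psi=2\delta\psi$. By \eqref{E-super},
$$
(A+\delta)f(a_i+x)\ge\tfrac12\delta e^{-s}\psi+\delta\,p_s*g_i-Cm^{-4}\psi\ge\tfrac13\delta w\,.
$$

The connected set $a_i+\overline{U_i}$ contains no zero of $F$, and $F$ vanishes whenever a coordinate belongs to $\pi q\Z$. Hence a sign change moves this set into $(0,\pi q)^m$. We take for $U$ the image of $a_i+U_i$, for $x_U$ the image of $a_i$, and we transport $w$ accordingly. These sets are disjoint because $U_i\subset D_i$, and there are at least $S/2$ of them.\hfill$\square$

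\section{From blocks to eigenfunctions of the cube}\label{S-eig}

\subsection{Products of blocks}

For $x=(x_1,\dots,x_n)\in(\R^m)^n$, define
$$
G(x)=\sum_{b=1}^nf(x_b)\prod_{b'\ne b}F(x_{b'})\,,\qquad\cA=\Delta+n+\delta=\delta+\sum_{b=1}^nA_b\,,
$$
where $A_b$ acts on $x_b$. Then $G$ is a sine polynomial with denominator $q$, and $\|G\|_*\le e^{Cm^2n}$. Each term contains only one factor $f$, so the frequencies of $G$ satisfy
\begin{equation}\label{E-spec}
\big||\zeta|^2-n\big|\le2m^{12}\,.
\end{equation}

Let $\cU$ be a product of $n$ of the sets given by Proposition~\ref{P-block}, repetitions being allowed. Let $x_\cU$ be the corresponding point. Changing the sign of $(F,f)$ in one block changes the sign of $G$. Up to the sign of $G$, we may therefore assume \eqref{P1}--\eqref{P3} in every block. On $\overline\cU$, put
$$
W(x)=\sum_{b=1}^nw(x_b)\prod_{b'\ne b}F(x_{b'})\ \ge\ e^{-mn}\,.
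$$
Since $\delta+4n\eta\le1$, the multinomial formula and \eqref{P1} give the first inequality below. The second follows from \eqref{P1}, \eqref{P2} and $n\eta\le2m^{-5}$:
\begin{equation}\label{E-G1}
|\cA^lG|\le C\,l!\,m^{10l}\,W\,,\qquad\cA G\ge\big(\tfrac13\delta-Cn\eta\big)W\ge\tfrac14\delta W\qquad\text{on }\overline\cU\,.
\end{equation}
By \eqref{P2}, we have $G\le3n\prod_bF(x_b)-\frac12W$. On $\partial\cU$, some $x_b$ lies on the boundary of its factor, so $W\ge12n\prod_bF(x_b)$ by \eqref{P3}. Thus
\begin{equation}\label{E-G2}
G\le-\tfrac14W\ \text{ on }\partial\cU\,,\qquad G(x_\cU)\ge W(x_\cU)\,.
\end{equation}

\subsection{Four additional variables}

Consider the entire function
$$
\Theta(t)=\sum_{i\ge0}\frac{(-t/4)^i}{i!\,(i+5)!}\,,
$$
for which $\Theta(r^2)=(2/r)^5J_5(r)$ and $\Theta'(r^2)=-\frac14(2/r)^6J_6(r)$. Let $t_0=j_{5,1}^2<81$. On $[0,t_0]$, we have $\Theta\ge0$, $\Theta'\le-c$, and $|\Theta^{(l)}|\le C$ for all $l$. Moreover $\Theta(t_0)=0$.

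The next lemma combines the dyadic rotations of Volder \cite{Vo} with the norming set argument of Jetter, St\"ockler and Ward \cite{JSW}.

\begin{lemma}\label{L-four}
There is a multiple $Q\le e^{Cm^2}$ of $q$ with the following property. If $\tau>0$ and $q^2\tau^2\in\Z$, there is a sine polynomial $Y_\tau$ on $\R^4$, with denominator $Q$, such that $-\Delta Y_\tau=\tau^2Y_\tau$ and
$$
\Big|\frac{Y_\tau(y)}{y_1y_2y_3y_4}-\Theta(\tau^2|y|^2)\Big|\le C\exp(-2^{m-4})\qquad\text{for }\tau|y|\le20\,.
$$
\end{lemma}

\noindent\textbf{Proof}. Let $\alpha_l=2\arctan2^{-l}$. Then $\alpha_0=\pi/2$, $\alpha_{l-1}\le2\alpha_l$, and $e^{i\alpha_l}=(2^l+i)^2/(4^l+1)$. By the greedy algorithm, every angle is within $2^{1-m}$ of a multiple of $\pi/2$ plus a subsum of $\alpha_1,\dots,\alpha_m$. The sine and cosine of such an angle have the denominator $q_0=\prod_{l=1}^m(4^l+1)\le e^{Cm^2}$.

Identify $\R^4$ with the quaternions. Every unit quaternion has the form $e^{\mathbf i\alpha}e^{\mathbf j\alpha'}e^{\mathbf i\alpha''}$. Hence every point of $\mathbb S^3$ is within geodesic distance $6\cdot2^{-m}$ of $\Sigma=\mathbb S^3\cap q_0^{-3}\Z^4$. Put $Q=qq_0^3$. By Lagrange's four-square theorem, there is $a\in\Z^4$ with $|a|=q\tau$. The set $\Sigma_\tau=\Sigma\,a/|a|$ is an isometric image of $\Sigma$, and $\tau\Sigma_\tau\subset Q^{-1}\Z^4$.

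Let $p$ be a real polynomial of degree at most $J=2^{m-4}$. Bernstein's inequality on great circles gives $\max_{\mathbb S^3}|p|\le2\max_{\Sigma_\tau}|p|$. By the Hahn--Banach theorem, there are real weights $b_\omega$, $\omega\in\Sigma_\tau$, with $\sum|b_\omega|\le2$, such that $\sum b_\omega p(\omega)$ is the mean of $p$ over $\mathbb S^3$ for all such $p$.

For $|z|\le20$, let
$$
\Phi_z(\omega)=\prod_{i=1}^4\frac{\omega_i\sin(\omega_iz_i)}{z_i}\,.
$$
By Cauchy's inequalities, $\Phi_z$ differs on $\mathbb S^3$ from its Taylor polynomial of degree $J$ by at most $Ce^{-J}$. The mean of $\Phi_z$ is that of $\omega_1\omega_2\omega_3\omega_4\,e^{i\omega\cdot z}$, divided by $z_1z_2z_3z_4$. Since $\omega_1\omega_2\omega_3\omega_4$ is a harmonic polynomial of degree $4$, the Funk--Hecke formula shows that this mean equals $c_0\Theta(|z|^2)$, with $c_0>0$ absolute. It now suffices to take $z=\tau y$ and
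$$
Y_\tau(y)=\frac1{c_0\tau^4}\sum_{\omega\in\Sigma_\tau}b_\omega\prod_{i=1}^4\omega_i\sin(\tau\omega_iy_i)\,.\eqno\square
$$

\begin{proposition}\label{P-eig}
Let $E=n+m^{24}$. There is a sine polynomial $u$ on $\R^{nm+4}$, with denominator $Q$, which satisfies $-\Delta u=Eu$ and has at least $\big(\theta(\pi Q)^m/(2v_m)\big)^n$ nodal domains in $(0,\pi Q)^{nm+4}$.
\end{proposition}

\noindent\textbf{Proof}. Let $K=(m^{24}-\delta)^{1/2}$. For each frequency $\zeta$ of $G$, put $\tau(\zeta)=(E-|\zeta|^2)^{1/2}$. Then $q^2\tau(\zeta)^2\in\Z$, and $K/2\le\tau(\zeta)\le2K$ by \eqref{E-spec}. Define
$$
u(x,y)=\sum_\zeta\widehat G(\zeta)\,e^{i\zeta\cdot x}\,Y_{\tau(\zeta)}(y)\,.
$$
This is a sine polynomial with denominator $Q$, and $-\Delta u=Eu$. The quotient $V=u/(y_1y_2y_3y_4)$ is continuous.

Fix $\cU$ as above. Let $x\in\overline\cU$ and $t=K^2|y|^2\le t_0$. Note that $\tau(\zeta)^2$ is the symbol of $K^2+\cA$, and that $\|G\|_*/W\le e^{Cm^{27}}$. By Lemma~\ref{L-four} and Taylor's formula for $\Theta$,
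$$
V(x,y)=\sum_{l\ge0}\frac{\Theta^{(l)}(t)}{l!}\Big(\frac t{K^2}\Big)^l\cA^lG(x)+O\big(e^{-m}W(x)\big)\,.
$$
By \eqref{E-G1}, the term $l=1$ is at most $-c\,t\,m^{-27}W$, and the terms $l\ge2$ add up to $O(t^2m^{-28}W)$. Therefore
\begin{equation}\label{E-V}
V(x,y)\le\Theta(t)\,G(x)-c\,t\,m^{-27}W(x)+Ce^{-m}W(x)\,.
\end{equation}

The right-hand side is negative when $t=t_0$. By \eqref{E-G2}, it is also negative when $x\in\partial\cU$, because $\Theta(t)+t\ge c$ on $[0,t_0]$. Thus $V<0$ on the whole boundary of $\cU\times\{K^2|y|^2<t_0\}$. On the other hand,
$$
V(x_\cU,0)\ge\big(\Theta(0)-Ce^{-m}\big)W(x_\cU)>0\,.
$$
Since $u$ vanishes on the hyperplanes $y_i=0$, it has a nodal domain contained in
$$
\cU\times\{y:\ K^2|y|^2<t_0,\ y_1,\dots,y_4>0\}\,.
$$
These sets are disjoint for different $\cU$, and there are at least $(\theta(\pi q)^m/(2v_m))^n$ of them. Odd reflections in the $x$ variables multiply the count by $(Q/q)^{nm}$.\hfill$\square$

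\subsection{Proof of Theorem~\ref{T-main}}

It remains to prove \eqref{E-goal}. For large $d$, take
$$
m=\lfloor d^{1/26}\rfloor\,,\qquad n=\lfloor(d-13)/m\rfloor\,,\qquad r=d-nm-4\,.
$$
Then $n\sim m^{25}$ and $9\le r\le m+8$. Let $\lambda\ge e^{\sqrt d}$ be an integer, and let $L$ be the largest integer such that $L^2Q^2E\le(1-1/d)\lambda$. Since $Q\le\exp(Cd^{1/13})$, we have $L\ge e^{\sqrt d/4}$. Hence
$$
L^2Q^2E\ge(1-2/d)\lambda\,,\qquad\lambda':=\lambda-L^2Q^2E\ge\lambda/d\,.
$$

We write the integer $\lambda'$ as a sum of $r$ large squares. Let $b=\lfloor\sqrt{\lambda'/r}\rfloor-1$. Choose $b'\in\{b,b+1\}$ so that $\lambda'-(r-1)b^2-b'^2$ is even. This number lies in $[0,4r(b+1)]$. By Lagrange's theorem it equals $2(e_1^2+\dots+e_4^2)$, with integers $|e_i|\le b/4$. Let $k_1,\dots,k_r$ consist of the eight numbers $b\pm e_i$, the number $b'$, and $r-9$ copies of $b$. Then
$$
k_1^2+\dots+k_r^2=\lambda'\,,\qquad k_i\ge\sqrt\lambda/d\,.
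$$

With $u$ as in Proposition~\ref{P-eig}, the function
$$
u(LQx,LQy)\prod_{i=1}^r\sin(k_iz_i)
$$
is a Dirichlet eigenfunction of $\cC_d$ with eigenvalue $\lambda$. Counting its nodal domains, we obtain
$$
M(\lambda)\ \ge\ \frac{(LQ)^{nm+4}}{Q^4}\Big(\frac{\theta\pi^m}{2v_m}\Big)^n\Big(\frac{\sqrt\lambda}d\Big)^r\ \ge\ e^{-Cn\ln m}\,\frac{\pi^d\lambda^{d/2}}{v_m^n\,E^{nm/2}}\,.
$$
Now $E^{nm/2}\le n^{nm/2}e^n$. By \eqref{E-size}, used in dimensions $m$ and $d$,
$$
v_m^n\,E^{nm/2}\le\Big(\frac{\pi e\,nm}2\Big)^{nm/2}e^{Cnm^{1/3}}\le v_d\,e^{Cnm^{1/3}}\,.
$$
Since $nm^{1/3}\le Cd^{38/39}$, this proves \eqref{E-goal}, and Theorem~\ref{T-main} with it. Corollary~\ref{C-main} follows from \eqref{E-size} and from $(\gamma(d)/\rho(d))^{1/d}\to\sqrt{2\pi/e}>3/2$.\hfill$\square$

\section{Examples and particular cases}\label{S-ex}

\paragraph{Unions of cubes.}
Let $\Omega$ be the interior of a finite union of closed cubes of a cubic grid. After scaling, our eigenfunctions vanish on all the hyperplanes of the grid, so they are Dirichlet eigenfunctions of $\Omega$. The nodal count and the volume are both multiplied by the number of cubes. By Weyl's law, for $d\ge d_0$,
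$$
\exp\big(-Cd^{38/39}\big)\,\gamma(d)\le\Pl(\Omega)\le\gamma(d)\,.
$$
This covers all boxes with commensurable sides.

\paragraph{The flat torus.}
The same functions are eigenfunctions of $(\R/2\pi\Z)^d$, with $2^d$ times as many nodal domains as in $\cC_d$. The same lower bound therefore holds for this torus.

\paragraph{Irrational boxes.}
If the inverse squares of the sides of a box are linearly independent over $\mathbb Q$, its spectrum is simple and its eigenfunctions are products of sines. Its Pleijel constant is then $\rho(d)$, see \cite{Bob}. An arbitrarily small change in the sides of the cube can thus divide $\Pl(\cC_d)$ by $(2\pi/e)^{d/2+o(d)}$.

\end{document}
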